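# Triangle-free geometric intersection graphs: log log n is sharp up to a power

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pawlik et al. showed that n scaled and translated copies of any arc-connected compact planar set X, other than an axis-aligned rectangle, can form a triangle-free family of chromatic number Ω(log log n). We prove the upper bound (log log n)^{9+o(1)} whenever X is a connected finite union of convex sets. Even for segments, the best previous bound was O(log n). We also show that translates of any arc-connected compact planar set are χ-bounded, which answers their Problem 2.

## 1. Previous and new results

We identify a family of sets with its intersection graph. Logarithms are to base 2. For an arc-connected compact X ⊂ ℝ², let f_X(n) be the largest chromatic number of a triangle-free family of at most n copies of X under translation and independent horizontal and vertical scaling.

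Pawlik, Kozik, Krawczyk, Lasoń, Micek, Trotter and Walczak [1] proved that f_X(n) ≥ log log n − O(1) unless X is an axis-aligned rectangle, possibly degenerate. In [2] they asked for the true order of growth for segments. The known upper bounds for triangle-free families are:

- O(log log n) for rectangular frames (Krawczyk, Pawlik and Walczak [6]) and L-shapes (Walczak [7]);
- O(log n) for segments (McGuinness [3]) and x-monotone curves (Rok and Walczak [4]);
- (log n)^{O(1)} for arbitrary curves (Fox and Pach [5]).

By the first item, the order of growth in [1] cannot be improved for all X. It remained possible that segments, ellipses or some polygon give exponentially larger chromatic number. Tomon [8] recently showed that lines in ℝ³ do give polylogarithmic chromatic number, and he records log log n and log n as the bounds for planar segments. We rule out such growth for all these planar shapes.

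**Theorem A.** Fix r. Every triangle-free family of n planar sets, each a connected union of at most r compact convex sets, has chromatic number at most (log log n)^{9+o(1)}. The same bound holds for circles, and for arcs any two of which have at most one common point.

Combining this with the construction of [1] gives a two-sided form of its main theorem.

**Corollary B.** Let X be a connected finite union of compact convex sets that is not an axis-aligned rectangle. Then

log log n − O(1) ≤ f_X(n) ≤ (log log n)^{9+o(1)}.

In particular, the smallest triangle-free family of copies of X with χ > k has 2^{2^{k^{Θ(1)}}} members.

For segments, only a singly exponential lower bound on this size was known. Our second theorem shows that scaling is needed in [1] for every shape.

**Theorem C.** For every arc-connected compact X ⊂ ℝ², the class of intersection graphs of translates of X is χ-bounded.

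The new part of Corollary B is the upper bound. We do not claim that its exponent is optimal, and we do not prove it for arbitrary curves.

**Method.** We cover the family by *combs*, which are ordered systems of disjoint teeth. A comb gives a labelling with O(log log n) labels. Inside one label class, we either reduce the complexity of a comb exponentially or find a new comb. Planarity allows at most six combs.

Section 3 adapts the multicover and ball-control ideas of Chudnovsky, Scott and Seymour [9], with proofs of the linear bounds we need. The labelling is inspired by the on-line colouring arguments of [6].

## 2. Setting and tools

A *region* is a connected subgraph of a fixed finite graph drawn without crossings in the sphere, viewed as a point set. We subdivide edges and add auxiliary arcs when convenient. Families are indexed, so repetitions are allowed.

A family of regions is *r-simple* if each member is a union of r regions, its *pieces*, and any two pieces of different members have connected or empty intersection. We prove the following statement.

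**Theorem A′.** For fixed r, every triangle-free r-simple family of n regions has chromatic number at most (log log n)^{9+o(1)}.

*Deduction of Theorem A.* For unions of convex sets, choose a point in each convex set and in each nonempty intersection of two of them. Replace each convex set by the convex hull of the chosen points it contains. Triangulate so that all these polygons, possibly degenerate, are subcomplexes, and replace each by its 1-skeleton. The result is r-simple and has the same intersection graph.

Arcs meeting pairwise at most once form a 1-simple family.

For a circle z of radius ρ, consider the circles of radius at least ρ that cross z. They are pairwise disjoint, so their discs are nested or disjoint. At most nine of these discs are inclusion-minimal, since each contains a disc of radius ρ lying within distance 3ρ of the centre of z. Cut z at a point inside each minimal disc and at a point outside all the discs. Each resulting arc meets each of these circles at most once. Hence the family is 10-simple. ∎

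We use three known facts.

**(T1)** There are constants c and ρ such that every nonempty intersection graph G of regions has a ball of radius ρ with chromatic number at least χ(G)/c. This follows from the finite asymptotic dimension of string graphs; see [10, Theorem 1.3 and the discussion following Theorem 1.4].

**(T2)** In a generic drawing of K₃,₃, the number of crossings between edges with no common end is odd (see [11]).

**(T3)** Given a finite set system of VC-dimension at most d and a probability measure on its ground set, some set of size bounded in terms of d and ε meets all its sets of measure at least ε [12]. Also, preimages and unions of boundedly many sets preserve bounded VC-dimension.

## 3. Lemmas on triangle-free families

In this section F is any triangle-free family of regions.

**Lemma 1.** There is an absolute constant M for which the following configuration is impossible: pairwise disjoint regions h₁,…,h₇, w₁,…,w_M, and members τ_{ip} ∈ F, each meeting h_i and w_p and none of the other listed regions.

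With three h's and three w's, the configuration is impossible if τ_{ip} ∩ τ_{jq} = ∅ whenever i ≠ j.

*Proof.* Choose a point in each listed region and draw an edge e_{ip} in h_i ∪ τ_{ip} ∪ w_p. Perturb the drawing slightly to make it generic. Edges with no common end cross only if the corresponding τ's meet. The second assertion now follows from (T2).

For the first, colour each pair p < q by the set of ordered pairs (i,j), i ≠ j, for which e_{ip} crosses e_{jq} an odd number of times. By Ramsey's theorem, we may assume that all pairs from {1,2,3} have the same colour. Write i → j if (i,j) belongs to this colour.

By (T2), every three indices span an odd number of arrows. Call {i,j} *odd* if it spans exactly one arrow. Every triple then contains one or three odd pairs. Split the seven indices into two classes, the first consisting of 1 and all j with {1,j} odd. All pairs within a class are odd.

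One class has at least four elements, so its tournament contains a transitive triple i → j, j → l, i → l. Then τ_{i1}, τ_{j2}, τ_{l3} form a triangle. ∎

Consequently, the open neighbourhoods in F have VC-dimension less than M + 7. Indeed, a shattered set is independent because it has a common neighbour, and for each of its pairs some member meets exactly that pair.

The next proof uses the minimax and ε-net argument of [13].

**Lemma 2.** Fix s and ℓ ≥ 2. Let W ⊂ F. For w ∈ W, let X(w), Y(w) ⊂ F contain w and have size at most s. Write w → v if a member of X(w) meets a member of Y(v). Then either

- there are ℓ members of W with no arrow between distinct ones, or
- there is S ⊂ W, of size bounded in terms of s and ℓ, such that every v ∈ W receives an arrow from S.

*Proof.* Suppose the first outcome fails, and let ν be a probability measure on W. Among ℓ independent samples, some two are joined by an arrow, possibly a loop. Hence some w sends arrows to a set of ν-measure at least ℓ⁻².

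By the minimax theorem, there is a probability measure giving every in-neighbourhood measure at least ℓ⁻². List X(w) as x₁(w),…,x_s(w), with repetitions. The in-neighbourhood of v is the union of the sets x_k⁻¹(N[y]) over k ≤ s and y ∈ Y(v). Thus the in-neighbourhoods have bounded VC-dimension, and (T3) gives S. ∎

**Lemma 3.** Let h₁,…,h_k be pairwise disjoint regions, disjoint from the members of W ⊂ F. Suppose that for each w ∈ W and each i, some τ_i(w) ∈ F meets w and h_i but no other h_j. Then χ(W) is bounded by an absolute constant in each of these cases:

1. k = 7;
2. k = 3, and τ_i(w) ∩ τ_j(v) = ∅ whenever i ≠ j.

*Proof.* Apply Lemma 2 with X(w) = {w, τ₁(w),…,τ_k(w)}, Y(w) = {w} and ℓ = max(M,3). Lemma 1 excludes the first outcome. So W is covered by boundedly many closed neighbourhoods, each of which is 2-colourable. ∎

**Lemma 4.** If F is nonempty, some ball of radius 2 in F has chromatic number at least χ(F)/C, for an absolute constant C.

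*Proof.* Put G₁ = F. For i = 1,2,3, use (T1) to choose a_i ∈ G_i and d_i ≤ ρ such that the set G_{i+1} of vertices at distance exactly d_i from a_i in G_i satisfies

χ(G_{i+1}) ≥ χ(G_i)/(c(ρ+1)).

We may assume χ(G₄) ≥ 2. For w ∈ G₄, let P_i(w) be a shortest path from a_i to w in G_i. Let X(w) consist of the vertices of these three paths, and Y(w) of the last two vertices of each.

Suppose three members of G₄ have no arrows between them, and let v, w be two of them. If i < j, then P_j(w) lies in G_{i+1}, so only the last two vertices of P_i(v) could meet a vertex of P_j(w). They do not, as there is no arrow. The nine paths therefore give a drawing of K₃,₃ contradicting (T2).

By Lemma 2, G₄ is covered by boundedly many balls of radius 2 in F. ∎

**Lemma 5.** Suppose that for each u ∈ F, the neighbours of u are covered by r specified subsets. Call distinct a and w *tied* if they lie in a common specified subset of some u. If the members tied to any one member have chromatic number at most κ, then χ(F) ≤ C_r(κ+1).

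*Proof.* Put N = 14r and V₁ = F. For i = 1,…,N, choose a_i by Lemma 4 in V_i. Let V_{i+1} consist of the members at distance exactly 2 from a_i in V_i that are not tied to a_i. Then

χ(V_{i+1}) ≥ χ(V_i)/C − 2 − κ.

We are done if some V_i is empty. Otherwise it suffices to bound χ(V_{N+1}) in terms of r.

The a_i are pairwise disjoint and no two are tied. Thus every member meets at most r of them. For w ∈ V_{N+1}, choose a common neighbour u_i(w) of a_i and w. Draw an arc from i to j ≠ i if u_i(w) meets a_j. This digraph has out-degree at most r − 1, so it is (2r−1)-colourable and has an independent set of size 7.

Partition V_{N+1} according to this 7-set, and apply Lemma 3 to each part. ∎

Let L and R be disjoint regions. A *link* between them is a component of z ∖ (L ∪ R), for some z ∈ F, whose closure meets both L and R.

**Lemma 6.** There is an absolute constant c₀ such that the members of F that avoid L ∪ R and meet a link have chromatic number at most c₀.

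*Proof.* Call the family of these members W. A member containing a link is not in W, so the members of W meeting a fixed link are independent. No three links pairwise intersect.

All links lie in the annulus between L and R, and each contains the interior of an arc from L to R. Fix a link λ₀. The other links meeting λ₀ are pairwise disjoint. Cut the annulus along the arc of λ₀. On the links avoiding λ₀, the relation "disjoint from and to the left of" is a partial order of width at most 2. By Dilworth's theorem, all links split into three classes of pairwise disjoint links.

Consider one class, μ₀,…,μ_s in cyclic order, and the members of W meeting it. Discard the independent set meeting μ₀. Each remaining member meets a nonempty interval of μ₁,…,μ_s. The intervals of adjacent members are disjoint, and their union is an interval.

For each member, specify its left neighbours and its right neighbours. A member tied to a then meets the first or the last link of a. Lemma 5 applies with r = κ = 2. ∎

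## 4. Combs and labels

From now on, V is a subfamily of a fixed triangle-free r-simple family of size n. We call W′ ⊂ W *large* if χ(W′) ≥ χ(W)/C − C, where C depends only on r. This notion survives a bounded number of iterations.

A *comb* for V consists of a closed disc D and at most n pairwise disjoint regions, its *teeth*, with these properties:

- Each tooth meets D in just one point, its *foot*, which has degree one in the tooth.
- Each member of V avoids D and meets a tooth.
- Each piece of a member of V has connected or empty intersection with each tooth.

A collection of combs is a *system* if:

- their discs are pairwise disjoint;
- V together with all teeth is triangle-free;
- every tooth that meets a member of V avoids the discs of the other combs.

A system for V is also a system for every subfamily. When passing to a subfamily, we keep all teeth.

Fix a comb of a system. Order its teeth along ∂D, starting at a point that is not a foot. An *interval* is a set of consecutive teeth, and K° denotes the interval K without its end teeth. Let span(v) be the smallest interval containing all teeth that meet v.

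For an interval I, let L_I be the union of the teeth before I and the arc of ∂D from their first foot to their last. Define R_I likewise from the teeth after I. An *I-link* is a link between L_I and R_I. There are none if either set is empty.

Say that *a catches u in I* if span(u) ⊂ I and, for every interval I′ with span(u) ⊂ I′ ⊂ I, the member u meets an I′-link contained in a.

A partition of the teeth into intervals, called *groups*, is *admissible* for V if, for each group, the members whose span lies in that group are independent. The partition into single teeth is admissible.

**Lemma 7.** Given an admissible partition with m ≥ 4 groups, there are V′ ⊂ V with χ(V′) ≥ χ(V)/O(log log m), and intervals I(v) ⊃ span(v) for v ∈ V′, such that:

- **(P1)** If a, u, v ∈ V′ and a catches u in I(v), then I(u) = I(v).
- **(P2)** If W ⊂ V′ and one tooth belongs to I(w) for all w ∈ W, then W has an admissible partition with at most ⌈log m⌉ + 1 groups.

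*Proof.* Arrange the groups, in order, as the leaves of a balanced binary tree. Identify each node with the union of its groups, and call it a *block*. The root has depth 1, and all depths are at most ⌈log m⌉ + 1.

For a block B, let Z(B) consist of the members with span in B that meet a B-link contained in a member of V. By Lemma 6, we can fix a proper c₀-colouring of each Z(B).

For v ∈ V, start at the smallest block containing span(v). Let J(v) be the maximal upward path from this block consisting of blocks B with v ∈ Z(B). It may be empty.

- If J(v) is empty, let I(v) be the starting block and give v the label 0.
- Otherwise, let I(v) be the block of J(v) whose depth is divisible by the highest power of 2. It is unique, since the depths are consecutive. Label v by this power and by its colour in Z(I(v)).

There are O(log log m) labels. Let V′ be a label class of largest chromatic number.

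In (P1), the block I(v) belongs to J(u). So the common label is not 0, and uniqueness gives I(u) = I(v).

For (P2), take the leaf containing the common tooth. As new groups, use this leaf and the siblings of the non-root nodes on its path to the root. The leaf satisfies the admissibility condition already.

Suppose distinct v, w ∈ W have their spans in one sibling B. Both I(v) and I(w) lie strictly above B, so the label is not 0. If I(v) is at least as high as I(w), then I(w) ∈ J(v), and uniqueness gives I(v) = I(w). Thus v and w have the same colour in Z(I(v)) and are nonadjacent. ∎

A comb equipped with such intervals is *prepared*. It stays prepared when V is replaced by a subfamily.

## 5. The geometric lemma

Fix a system for V, and a subfamily of V with chromatic number above a suitable constant. Apply Lemma 5 to this subfamily, specifying for each piece of u the neighbours that meet that piece. After a further partition into r² parts, we obtain a *ball*, consisting of:

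- a member a of the subfamily and a piece A of a;
- a large subset of the subfamily, the *core*, whose members avoid a;
- for each w in the core, a member u(w) of the subfamily, adjacent to a and w, with a piece P(w) meeting both A and w.

The partition ensures that all P(w) have the same index among the r pieces. Distinct members u(w) are disjoint, since they meet a. Hence distinct pieces P(w) are disjoint too. Fix a vertex q(w) ∈ P(w) ∩ A.

Consider the nonempty sets t ∩ A, for teeth t of all combs, and the components of the sets u(w) ∩ A. They are connected, and distinct ones are disjoint by triangle-freeness. Fix a spanning tree T of A that restricts to a spanning tree of each of them.

The ball is *free of a comb on W*, for a subset W of the core, if some subtree of T contains q(w) for every w ∈ W and avoids every tooth of that comb meeting a member of W. This property passes to subsets of W.

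**Lemma 8.** Fix a ball, a comb, and a subset W of the core. There is a large W₁ ⊂ W such that either the ball is free of the comb on W₁, or there is an interval K ⊂ span(a) with these properties:

1. Every member of W₁ meets a tooth of K.
2. Suppose I ⊂ K° is an interval and all members of W₂ ⊂ W₁ have their spans in I. Then there is a large W₃ ⊂ W₂ such that either the ball is free of the comb on W₃, or a catches u(w) in I for every w ∈ W₃.

*Proof.* Contract each of the distinguished subtrees of T to a point. The ambient space remains a sphere, and no intersection between members or teeth is created or lost. Each tooth t meeting T now meets it in a single point p(t). Each u(w) meets T in at most r points and avoids all teeth that meet T. Freeness and catching, as established below, lift back by taking preimages.

Only teeth of the fixed comb are considered in this proof.

*Step 1: finding K.* On the members of W that meet no tooth meeting T, the ball is free, as witnessed by T. So, after losing a factor 2, we may assume that every member of W meets such a tooth. We may also assume that there are at least two such teeth, since otherwise χ(W) ≤ 1.

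In each tooth t meeting T, choose a path from its foot to p(t), called its *stem*. By Lemma 6, applied to ∂D and T, the members of W meeting a stem have chromatic number at most c₀. Delete them and keep a connected component of largest chromatic number. Its union lies in one sector of the annulus between D and T, bounded by the stems of two teeth t_L and t_R.

Let σ be the path in T from p(t_L) to p(t_R). Let α be the arc of ∂D between their feet that does not border this sector. The two stems, σ and α form a simple closed curve. Let Ω be its closed side not containing the interior of D. Then Ω contains all stems and avoids the retained members of W.

Call a tooth a *rung* if it meets σ. The stems of the rungs are disjoint crosscuts or sides of Ω. Thus the rungs occur in the same order along α and σ.

Every tooth meeting both T and a retained member is a rung. Indeed, unless it is t_L or t_R, it can leave Ω only through σ.

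The starting point of the order on teeth cuts α into at most two arcs. Keep a large set W₁ whose members all meet a rung with foot on the same one of these arcs. Let K run from the first to the last rung on that arc. Then K ⊂ span(a), and property 1 holds.

*Step 2: if w ∈ W₁ and span(u(w)) ⊂ I ⊂ K°, then a catches u(w) in I.* Write u = u(w), and choose a tooth t meeting u. It avoids T. So it lies in the part of Ω between the stems of two consecutive rungs t⁻ and t⁺ of K.

The member u also meets w, which lies outside Ω. Since u avoids D and the rungs, it meets σ at a point x strictly between p(t⁻) and p(t⁺).

Let span(u) ⊂ I′ ⊂ I. Take the open subpath of σ between the last rung of K before I′ and the first rung of K after I′. It contains x and meets no tooth outside I′. Hence it lies in an I′-link contained in a, as required.

To prove property 2, we may therefore assume, after losing a factor 2, that u(w) meets a tooth outside I for every w ∈ W₂. Let O be the union of the teeth outside I and the arc of ∂D that joins their feet and avoids the feet of I. This is a region. It meets all these u(w) and avoids all members of W₂.

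*Step 3: moving the contacts of u(w) to one side.* Let π: T → σ map each point to its nearest point of σ in the tree. For U ⊂ W₂, let S(U) be the open subpath of σ between the first and last rungs meeting a member of U. It is empty if there are fewer than two such rungs. Put

n_U(w) = |{x ∈ u(w) ∩ T : π(x) ∈ S(U)}| ≤ r.

**Claim.** There is U′ ⊂ U with χ(U′) ≥ χ(U) − c₀ such that n_{U′}(w) < n_U(w) for every w ∈ U′ with n_U(w) > 0.

We may assume S(U) is nonempty. Let b be the closure of π⁻¹(S(U)), a subtree of T. The set b ∩ Ω lies between the stems of the two rungs bounding S(U), both of which belong to I. The stem of a tooth outside I lies in Ω and avoids that part of Ω. Hence b avoids O.

If n_U(w) > 0, choose a path γ_w in u(w) from a point x_w ∈ b to O, with interior avoiding b ∪ O. Since u(w) avoids the rungs, π(x_w) ∈ S(U). By Lemma 6, applied to b and O, there is a connected subfamily U′ that avoids all these paths and has χ(U′) ≥ χ(U) − c₀. As S(U′) ⊂ S(U), it suffices to show that π(x_w) ∉ S(U′).

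Suppose otherwise, and let t′ and t″ be the rungs bounding S(U′). There are three internally disjoint paths from p(t′) to p(t″):

- Q₁, along their stems and α;
- Q₂, along σ;
- Q₃, in t′ ∪ t″ ∪ ⋃U′, with interior outside Ω.

The third path exists because ⋃U′ is connected and lies outside Ω, while t′, t″ ∈ K° can leave Ω only at p(t′) and p(t″).

The face of this theta graph bounded by Q₁ ∪ Q₂ lies in Ω. So the interior of D lies in the face bounded by Q₁ ∪ Q₃. The same face contains O, which is connected, touches D and avoids the theta graph. The point π(x_w) lies in the interior of Q₂, outside the closure of that face.

Now follow T from π(x_w) to x_w, and then follow γ_w to O. This route avoids D, t′, t″ and ⋃U′, so it avoids Q₁ ∪ Q₃. This contradiction proves the claim.

Apply the claim r times. We obtain a large U ⊂ W₂ with π(q(w)) ∉ S(U) for all w ∈ U. We may assume U is nonempty. After losing a factor 2, and by symmetry, all these projections lie at or before p(t′), where t′ is the first rung meeting U. Delete the independent set of members meeting t′, and call the remainder W₃.

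The preimage under π of the part of σ up to p(t′) is a subtree containing every q(w), w ∈ W₃. Every tooth meeting both T and a member of W₃ is a rung after t′, so it avoids this subtree. Thus the ball is free of the comb on W₃. ∎

## 6. Proof of Theorem A′

**Lemma 9.** Suppose V has a system of at most six prepared combs, and χ(V) exceeds a constant depending on r. Then there is a large W ⊂ V such that either

1. the system extends by one comb to a system for W; or
2. for some comb, one tooth belongs to I(w) for every w ∈ W.

*Proof.* Start with W = V and perform 13 rounds. Each round replaces W by a large subset a bounded number of times.

In round j, choose a ball in the current W, with data a_j, u_j, T_j, and replace W by its core. Then do the following for each comb in turn.

First apply Lemma 8 to ball j, and replace W by W₁. If the ball is free, mark j as free for this comb and go to the next comb. Otherwise we obtain an interval K_j.

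If the members w for which I(w) contains an end tooth of K_j have chromatic number at least χ(W)/2, outcome 2 holds on a large subset, and we stop. Otherwise delete these members. Every remaining I(w) meets K_j and contains neither end, so

I(w) ⊂ K_j° ⊊ K_j ⊂ I(a_j) for all w ∈ W.  (1)

Next consider each i < j not yet marked free for this comb. By (1) from round i, we have I(a_j) ⊂ K_i°. By (1) from round j, all spans of members of W lie in I(a_j). So property 2 of Lemma 8 applies to ball i and the interval I(a_j). After shrinking W, either we mark i as free, or (P1) gives

I(u_i(w)) = I(a_j) for all w ∈ W.  (2)

Suppose all 13 rounds finish. The final W is nonempty. If three indices i < j < l are unmarked for the same comb, then (2) gives I(a_j) = I(a_l). But (1) from round j gives I(a_l) ⊊ I(a_j). Hence each comb has at most two unmarked indices, and some ball is free of all the combs on W.

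Intersect the subtrees witnessing this, or take its whole tree if there are no combs. We obtain a subtree h containing every q(w), w ∈ W. It avoids the old discs, the members of W, and all teeth meeting them. Let D be a sufficiently thin disc neighbourhood of h.

For each w ∈ W, choose a component of the graph P(w) − V(h) that meets w. Extend each chosen component to ∂D along one edge of P(w) joining it to h. These are the new teeth. Distinct ones are disjoint, and there are at most n.

A piece of a member of W meets P(w) in a connected or empty set avoiding h. So it has connected or empty intersection with each new tooth. The new teeth lie in members of V ∖ W. Hence they avoid the old discs and create no triangle with W and the old teeth. This gives outcome 1. ∎

Now start with the whole family and the empty system. Every new comb starts unprepared, with its partition into single teeth. Stop as soon as χ(V) is at most a sufficiently large constant depending on r. Until then, perform the first applicable operation below.

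**Split.** Suppose a comb has at most three groups. Delete the members whose span lies in one group, reducing χ by at most 3. After losing another factor 2, all remaining members meet teeth on both sides of one fixed boundary between groups. Replace D by two disjoint discs inside it, one carrying the teeth on each side. This replaces the comb by two new combs and preserves the system conditions.

**Prepare.** If a comb is unprepared, apply Lemma 7.

**Advance.** Otherwise apply Lemma 9 and replace V by W. In outcome 1, add the new comb. In outcome 2, use (P2) to replace that comb's m groups by at most ⌈log m⌉ + 1 groups, and declare it unprepared.

While the process continues, Lemma 3 implies two restrictions.

- There are at most six combs. In particular, Lemma 9 is applicable.
- No three combs descend by splitting from one added comb, since their teeth would be pairwise disjoint.

Thus, if f combs have been added and s splits made, then f + s ≤ 6 and s ≤ f. At most f + 2s ≤ 9 combs are therefore ever prepared.

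For one comb, the successive numbers of groups satisfy m₀ ≤ n and m_{j+1} ≤ ⌈log m_j⌉ + 1, which is less than m_j when m_j ≥ 4. So it is prepared O(log* n) times.

Put Λ = log log n. The first preparation of a comb loses a factor O(Λ), the second O(log Λ), and each later one O(log log Λ). Since log* n = log* Λ + O(1), the product of these factors is at most Λ^{1+o(1)}.

There are O(log* n) other operations. Each loses a constant factor, so together they lose Λ^{o(1)}. The final family has bounded chromatic number. The original family therefore has chromatic number at most Λ^{9+o(1)}. ∎

## 7. Proof of Theorem C

We use the theorem of Rok and Walczak [4] that arcs in a closed half-plane, each meeting its boundary exactly in one endpoint, form a χ-bounded class.

Tile the plane by half-open squares of small side δ, depending only on X. Colour them periodically so that distinct squares of one colour are more than diam X apart. It suffices to treat translates whose translation vectors lie in a single square.

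If X − X contains a neighbourhood of 0, these translates pairwise intersect for small δ, and we are done. Otherwise there are vectors v_k → 0 with X ∩ (X + v_k) = ∅. Passing to a subsequence and rotating, assume that their directions tend to the vertical. We establish two properties of X.

*X contains no triod*, that is, no three arcs disjoint except for a common end. Suppose it does. Take a small disc centred at the common end, and cut each leg where it first reaches the boundary. The legs divide the open disc into three sectors.

Along a subsequence, the translated centres lie in one sector, say the one between legs 1 and 2. Let y be an interior point of leg 3. For large k, the translated subarc from the centre to y stays in the open disc and avoids X. It therefore stays in that sector. Hence y is in the closure of the sector, a contradiction.

*Every arc in X is weakly x-monotone.* Otherwise, by symmetry, there are an arc γ, parameters s₁ < s₂ < s₃ and a number c with

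x(γ(s₂)) > c > max{x(γ(s₁)), x(γ(s₃))}.

Choose linear functionals f_k converging to x with f_k(v_k) = 0. For large k, take the maximal subarc around γ(s₂) whose interior lies in {f_k > c}. Its ends lie on the line {f_k = c}. Their distance is bounded below independently of k, because the subarc contains a fixed parameter neighbourhood of s₂.

For large k, this subarc and its translate by v_k have alternating ends on that line and lie in the same half-plane. They must intersect, a contradiction.

Now consider a finite family of translates. If X has zero horizontal width, we have an interval graph. Otherwise take δ smaller than that width.

Choose finitely many points of X witnessing all intersections in the family, and add a leftmost and a rightmost point. Joining them successively by arcs gives a finite tree in X. As X has no triod, this tree is an arc γ. Its translates have the same intersection graph as the original family.

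The arc γ is weakly x-monotone, and only countably many vertical lines meet it in more than one point. By the choice of δ, some vertical line meets every translate of γ in exactly one interior point. Apply [4] to the left halves and to the right halves, and take the product of the two colourings. This is a proper colouring with a number of colours bounded in terms of the clique number. ∎

## References

1. A. Pawlik, J. Kozik, T. Krawczyk, M. Lasoń, P. Micek, W. T. Trotter, B. Walczak, *Triangle-free geometric intersection graphs with large chromatic number*, Discrete Comput. Geom. 50 (2013), 714–726.
2. The same authors, *Triangle-free intersection graphs of line segments with large chromatic number*, J. Combin. Theory Ser. B 105 (2014), 6–10.
3. S. McGuinness, *Colouring arcwise connected sets in the plane I*, Graphs Combin. 16 (2000), 429–439.
4. A. Rok, B. Walczak, *Outerstring graphs are χ-bounded*, arXiv:1312.1559.
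5. J. Fox, J. Pach, *Applications of a new separator theorem for string graphs*, Combin. Probab. Comput. 23 (2014).
6. T. Krawczyk, A. Pawlik, B. Walczak, *Coloring triangle-free rectangle overlap graphs with O(log log n) colors*, arXiv:1301.0541.
7. B. Walczak, *Coloring triangle-free L-graphs with O(log log n) colors*, arXiv:2002.10755.
8. I. Tomon, *Geometric triangle-free graphs of large chromatic number*, arXiv:2610.03517.
9. M. Chudnovsky, A. Scott, P. Seymour, *Induced subgraphs of graphs with large chromatic number. V. Chandeliers and strings*, arXiv:1609.00314.
10. T. Abrishami, M. Briański, J. Davies, X. Du, J. Masaříková, P. Rzążewski, B. Walczak, *Burling graphs in graphs with large chromatic number*, arXiv:2510.19650.
11. D. J. Kleitman, *A note on the parity of the number of crossings of a graph*, J. Combin. Theory Ser. B 21 (1976).
12. D. Haussler, E. Welzl, *ε-nets and simplex range queries*, Discrete Comput. Geom. 2 (1987).
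13. N. Alon, G. Brightwell, H. A. Kierstead, A. V. Kostochka, P. Winkler, *Dominating sets in k-majority tournaments*, J. Combin. Theory Ser. B 96 (2006).
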